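\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\pf}{\noindent\textbf{Proof}. }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{On Multi-Dimensional Smooth Flow\\ at and beyond the Critical Speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady irrotational flow past a smooth obstacle in $n$ dimensions $(n\geq2)$. We prove that the sonic limit of the subsonic flows, previously obtained as a weak solution, is $C^\infty$ up to the obstacle and is sonic only on the obstacle. We then prove that a generic obstacle admits no smooth flow with a supersonic point, whatever the subsonic velocity at infinity. This carries Morawetz's non-existence theory from plane profiles to every dimension, with no assumption of symmetry or convexity and none on the shape of the supersonic region.
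\end{abstract}

\noindent{\bf 2020 MR Subject Classification}\quad 76H05, 35M12, 35J70, 35B65

\section{Introduction}

Steady irrotational flow in $\R^n$ $(n\geq2)$ is governed by the Euler equations
\begin{equation}\label{euler}
\curl u=0,\qquad \dv(\rho u)=0,\qquad \dv(\rho u\otimes u+pI)=0
\end{equation}
for the velocity $u$, the density $\rho$ and the pressure $p$. For a polytropic gas, $p=\rho^\gamma/\gamma$ with $\gamma>1$, Bernoulli's law expresses the density and the sound speed $c$ through the flow speed $q=|u|$:
\begin{equation}\label{bern}
\rho(q)=\Big(1-\frac{\gamma-1}{2}q^2\Big)^{\frac1{\gamma-1}},\qquad c^2=1-\frac{\gamma-1}{2}q^2 .
\end{equation}
A point is subsonic, sonic or supersonic according as $q$ is less than, equal to or greater than $q_{cr}=\sqrt{2/(\gamma+1)}$. For a Lipschitz velocity, \eqref{euler} reduces to
\begin{equation}\label{eq}
\curl u=0,\qquad \dv m(u)=0,\qquad m(u)=\rho(|u|)u .
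\end{equation}
The type of \eqref{eq} is determined by the matrix
\begin{equation}\label{A}
A(u)=Dm(u)=\rho\,(I-\tau\otimes\tau+k\,\tau\otimes\tau),\qquad \tau=\frac uq,\quad k=1-\frac{q^2}{c^2}.
\end{equation}
Note that $(\rho q)'=\rho k$, and that $(\rho q)''<0$ at $q_{cr}$. Everything below applies equally to isothermal flow.

Subsonic flows past an obstacle were constructed by Shiffman \cite{Sh} and Bers \cite{Be1} in the plane, and by Finn and Gilbarg \cite{FG}, Dong \cite{Do} and Dong and Ou \cite{DO} in higher dimensions. For nozzles see Xie and Xin \cite{XX} and Du, Xin and Yan \cite{DXY}. These flows exist until the speed at infinity reaches a critical value, at which the maximal speed tends to $q_{cr}$. Two questions then arise, see \cite{Be2}. Is there a smooth flow at the critical value? Are there smooth flows with a supersonic region beyond it?

On the first question, Chen, Dafermos, Slemrod and Wang \cite{CDSW} and Xie and Xin \cite{XX} obtained the sonic limit in the plane by compensated compactness. Huang, Wang and Wang \cite{HWW} did so in every dimension, and Chen, Huang and Wang \cite{CHW} treated the full Euler equations. This method yields a bounded measurable velocity. For plane flows, sonic points were studied by Gilbarg and Shiffman \cite{GS} and by Wang and Xin \cite{WX1}, who also constructed Lipschitz sonic-subsonic flows in symmetric nozzles and located their sonic points \cite{WX2}. The theory of degenerate convex functionals gives continuity of the gradient for large classes of plane problems \cite{DS}, but strict convexity alone does not give it in higher dimensions \cite{Moo}.

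The second question is the subject of the transonic controversy. The hodograph method produces smooth transonic flows past special profiles \cite{Be2}. Frankl, Busemann and Guderley argued that such flows must be exceptional. Morawetz \cite{Mo} proved that a smooth transonic flow past a symmetric profile does not survive perturbations of a supersonic arc containing the point of maximal speed. See Cook \cite{Co} for profiles without symmetry, \cite{An} for a later instability result, and the survey \cite{Ch}. Morawetz's proof rests on the hodograph transformation, which linearizes the equations only in the plane. We know of no corresponding theorem for $n\geq3$.

In this paper we treat both questions for all $n\geq2$, for obstacles bounded by a smoothly embedded sphere. Theorem \ref{obstacle} states that \emph{the sonic limit is $C^\infty$ up to the boundary and is strictly subsonic off the boundary}. Theorem \ref{generic} states that \emph{for a dense $G_\delta$ set of obstacles there is no smooth transonic flow, for any subsonic velocity at infinity}. Thus the smooth subsonic flows always reach the sonic speed, and generically no smooth flow exceeds it.

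The first result comes from a Liouville theorem and a Bernstein estimate, which bound $\nabla u$ independently of the Mach number. The second comes from an a priori estimate for the linearized equation of mixed type. As in Morawetz's work, the point is that the boundary condition on a supersonic part of the wall is overdetermined. Our multiplier, however, is nonlocal: its main part is the velocity potential times the Hilbert transform along streamlines. With this multiplier the sign-changing coefficient $k$ enters only through a smoothing term. This is why nothing needs to be known about the sonic surface.

Section 2 establishes a regularity framework for sonic-subsonic flows, and Section 3 applies it to obstacles and nozzles. Section 4 contains the estimate for the linearized transonic problem, and Section 5 the non-existence theorems. From now on $c$ and $C$ denote positive constants, $X\lesssim Y$ means $X\leq CY$, and $\nu$ is the unit normal of the wall pointing into the fluid.

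\section{Regularity Framework for Sonic-Subsonic Flow in $n$ Dimensions}

Let $\Omega\subset\R^n$ be a domain with smooth, possibly empty, boundary, and let $U\subset\R^n$ be open. Consider a sequence $u^\ep$ satisfying the following conditions:

\medskip
(A.1) $u^\ep\in C^\infty(\bar\Omega\cap U)$ and $|u^\ep|\leq q_{cr}$;

(A.2) $u^\ep$ solves \eqref{eq} in $\Omega\cap U$, and $u^\ep\cdot\nu=0$ on $\partial\Omega\cap U$.

\begin{theorem}[Regularity Framework]\label{frame}
Assume (A.1) and (A.2).

(i) $\nabla u^\ep$ is uniformly bounded on compact subsets of $\bar\Omega\cap U$. Hence a subsequence converges locally uniformly to a locally Lipschitz solution $u$.

(ii) If $x_0\in\Omega\cap U$ is a sonic point of $u$, then $u\equiv u(x_0)$ on the component of $\{x\in\Omega\cap U:(x-x_0)\cdot u(x_0)=0\}$ containing $x_0$.

(iii) If $u$ has no sonic point in $\Omega\cap U$, then the subsequence converges with all derivatives, uniformly on compact subsets of $\bar\Omega\cap U$. Sonic points on $\partial\Omega$ are allowed.
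\end{theorem}

We prepare the proof with four lemmas. A \emph{Lipschitz flow} will mean a locally Lipschitz solution of \eqref{eq} with $|u|\leq q_{cr}$. For such a flow we put
\[
S=\nabla u,\qquad w=\tfrac12(q_{cr}^2-q^2),\qquad L=\dv(A(u)\nabla\,\cdot\,).
\]
The matrix $S$ is symmetric. Differentiating \eqref{eq} gives, in the weak sense,
\begin{equation}\label{Lw}
Lu_i=0,\qquad Lw=-\tr(AS^2).
\end{equation}

\begin{lemma}\label{DG}
Every Lipschitz flow satisfies
\begin{equation}\label{hardy}
\int\zeta^2|S|^2\leq C\int A\nabla\zeta\cdot\nabla\zeta
\end{equation}
for Lipschitz $\zeta$ with compact support. Moreover, for each $\delta>0$ there is $\delta'=\delta'(\delta,n,\gamma)>0$ with the following property. If $|\bar u|\leq q_{cr}$ and the mean of $|u-\bar u|$ over a ball $B_r$ is at most $\delta'$, then $|u-\bar u|\leq\delta$ in $B_{r/2}$.
\end{lemma}

\pf In an orthonormal frame with first vector $\tau$ we have $A=\rho\operatorname{diag}(k,1,\dots,1)$, and $k$ is comparable to $w$. So $A\geq cwI$. Also $\tr(AS^2)$ controls the square of every entry of $S$, except that of $S_{11}$ when $q$ is near $q_{cr}$, and $\partial_1w=-qS_{11}$. For $0<\sigma\leq1$ let $s_\sigma=\sqrt{w+\sigma}$. By \eqref{Lw},
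\begin{equation}\label{Ls}
Ls_\sigma\leq-cE_\sigma,\qquad E_\sigma=\tr(AS^2)+\frac{w|\nabla w|^2}{w+\sigma},\qquad \lim_{\sigma\to0}E_\sigma\geq c|S|^2\quad\mbox{a.e.}
\end{equation}
Here we used that $\nabla w=0$ a.e.\ on $\{w=0\}$. Testing with $\zeta^2/s_\sigma$ gives $c\int E_\sigma\zeta^2/s_\sigma\leq\int A\nabla\zeta\cdot\nabla\zeta$, and \eqref{hardy} follows.

Let $f=(\pm(u_i-\bar u_i)-l)_+$ with $l>0$, and let $\eta$ be a cutoff. Testing $Lu_i=0$ with $\eta^2f$ gives $\int A\nabla(\eta f)\cdot\nabla(\eta f)=\int f^2A\nabla\eta\cdot\nabla\eta$. Hence, by \eqref{hardy},
\begin{equation}\label{cacc}
\int|\nabla(\eta f^2)|^2\leq C\int f^2|\nabla\eta|^2 .
\end{equation}
We now apply De Giorgi's iteration. Scale to $r=1$, and let $Y_j$ be the measure of the set where $|x|<\frac12+2^{-j-1}$ and $\pm(u_i-\bar u_i)>(1-2^{-j-1})\delta/n$. By \eqref{cacc} and Sobolev's inequality, $Y_{j+1}\leq C_\delta^{\,j+1}Y_j^{1+\alpha}$ with $\alpha=\alpha(n)>0$. Therefore $Y_j\to0$ if $Y_0$ is small, which is the case when $\delta'$ is small.
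\epf

The next lemma is a strong maximum principle for sequences, in the spirit of Bony \cite{Bo1} and of the Hopf lemma in \cite{GS}. It does not assume a uniform Lipschitz bound.

\begin{lemma}\label{prop}
Let $u^j$ be Lipschitz flows in an open set $V$, and let $|e|=1$. Let $\Sigma_e$ be the set of $x\in V$ such that, along some subsequence, $u^j(x_j)\to q_{cr}e$ for some points $x_j\to x$. Then for every hyperplane $\Pi\perp e$, the set $\Sigma_e\cap\Pi$ is open and closed in $V\cap\Pi$.
\end{lemma}

\pf We first prove a comparison principle. For a Lipschitz flow let $G=q_{cr}-u\cdot e+\sqrt w$. Then $G\geq0$, and $G$ is small exactly when $u$ is close to $q_{cr}e$. There is $C_0=C_0(n,\gamma)$ such that, for a ball $B$ and a smooth function $b$,
\begin{equation}\label{comp}
b<G\mbox{ on }\partial B,\quad A^{ij}\partial_{ij}b>C_0|\nabla b|^2\mbox{ on }\{b>G\}\quad\Longrightarrow\quad b\leq G\mbox{ in }B.
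\end{equation}
Indeed, let $G_\sigma=q_{cr}-u\cdot e+s_\sigma$ and $\zeta=(b-G_\sigma)_+$. By \eqref{Lw} and \eqref{Ls},
\[
0\leq\int_B A\nabla\zeta\cdot\nabla\zeta\leq-\int_B\zeta\,\big(A^{ij}\partial_{ij}b-C|S||\nabla b|+cE_\sigma\big).
\]
Letting $\sigma\to0$ gives $\int_B(b-G)_+(A^{ij}\partial_{ij}b-C_0|\nabla b|^2)\leq0$, which proves \eqref{comp}.

The set $\Sigma_e$ is closed in $V$. Suppose that $x_0\in\Sigma_e\cap\Pi$, $x_1\in\Pi\setminus\Sigma_e$ and $B_{2|x_0-x_1|}(x_1)\subset V$. Take a small closed ball about $x_1$ that misses $\Sigma_e$, and dilate it in the directions of $\Pi$ until it first touches $\Sigma_e$, at a point $x_2$. We obtain an open ellipsoid $\{g>0\}$ disjoint from $\Sigma_e$, with $g$ quadratic. The poles have not moved, so $x_2$ is not a pole and $\nabla g(x_2)$ is not parallel to $e$. On a small ball $B=B_r(x_2)$ put
\[
\tilde g=g-|x-x_2|^2,\qquad b=\mu\big(\exp(\lambda\tilde g)-\exp(-\lambda r^2/2)\big).
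\]
For $r$ small, $A(u)\nabla\tilde g\cdot\nabla\tilde g\geq c$ in $B$ whenever $u$ is near $q_{cr}e$. Choose $\lambda$ large and then $\mu>0$ small. On $\{b>G^j\}$ the velocity $u^j$ is then near $q_{cr}e$, and the differential inequality in \eqref{comp} holds. On $\partial B$ we have either $b<0$ or $g\geq r^2/2$. The compact set $\{g\geq r^2/2\}$ misses $\Sigma_e$, so $G^j\geq c$ on it for large $j$. Thus $b<G^j$ on $\partial B$ if $\mu$ is small. By \eqref{comp}, $G^j\geq b$ in $B$ for all large $j$. Since $b(x_2)>0$, this contradicts $x_2\in\Sigma_e$.
\epf

\begin{lemma}[Liouville Theorem]\label{liou}
A Lipschitz flow in $\R^n$ is constant.
\end{lemma}

\pf Let $K$ be the closure of $u(\R^n)$. By Straszewicz's theorem, the convex hull of $K$ is the closed convex hull of its exposed points, and these lie in $K$.

Suppose that an exposed point $\bar u$ is subsonic, and let the linear function $e\cdot u$ expose it. For $l$ slightly less than $e\cdot\bar u$, the function $f=(e\cdot u-l)_+$ is a subsolution of $L$, and $A$ is uniformly elliptic on $\{f>0\}$. We may replace $A$ by $I$ elsewhere. The weak Harnack inequality \cite[Theorem 8.18]{GT} for $\sup f-f$ shows that the mean of $\sup f-f$ over $B_R$ tends to $0$ as $R\to\infty$. So does the mean of $|u-\bar u|$, and Lemma \ref{DG} gives $u\equiv\bar u$.

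If $K$ lies on a line $\R e$, then $\curl u=0$ shows that $u$ depends only on $x\cdot e$. Then $m(u)$ is constant, and hence so is $u$.

In the remaining case $K$ contains sonic vectors $q_{cr}e$ and $q_{cr}e'$ with $e'\neq\pm e$. By \eqref{hardy} there are $R_j\to\infty$ such that $u^j(x)=u(R_jx)$ converges in $L^2_{loc}$ to some $v\in H^1_{loc}$. For this sequence $0\in\Sigma_e$, so Lemma \ref{prop} gives $e^\perp\subset\Sigma_e$. If $x$ is a Lebesgue point of $v$, Lemma \ref{DG} shows that $u^j(x_j)\to v(x)$ whenever $x_j\to x$. Almost every point of a hyperplane is a Lebesgue point of an $H^1$ function, and the Lebesgue values give the trace \cite{EG}. Hence the trace of $v$ is $q_{cr}e$ on $e^\perp$, and likewise $q_{cr}e'$ on $e'^\perp$. On almost every circle of radius $r$ about the axis $e^\perp\cap e'^\perp$ we then have $\int|\nabla v|^2\geq c/r$. This contradicts $v\in H^1_{loc}$.
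\epf

\begin{lemma}\label{bernstein}
For $|\bar u|\leq q_{cr}$ there are $\delta_0,C>0$ with the following property. Suppose that either $B_1\subset\Omega$, or the signed distance $d$ to $\partial\Omega$, positive in $\Omega$, is within $\delta_0$ in $C^5(B_1)$ of an affine function whose gradient is orthogonal to $\bar u$. If $u$ satisfies (A.1) and (A.2) with $U=B_1$, and $|u-\bar u|\leq\delta_0$, then $|\nabla u|\leq C$ in $\bar\Omega\cap B_{1/2}$.
\end{lemma}

\pf For $|\bar u|<q_{cr}$ this is the classical estimate for a uniformly elliptic conormal problem \cite{LU}. Let $|\bar u|=q_{cr}$. Extend $\nu$ by $\nu=\nabla d$; if $B_1\subset\Omega$, put $d=0$ and $\nu=0$. Let $e(x)$ be the normalized projection of $\bar u$ on $\nu(x)^\perp$, and set
\begin{gather*}
\hat S=S+\nu\otimes(D^2d\,u)+(D^2d\,u)\otimes\nu,\qquad Z=|\hat S|+2|\hat S(e,e)|,\\
\chi(x,u)=-\Lambda\,e\cdot u+K|u-q_{cr}e|^2,\qquad W=\log Z+\chi+\log\eta+C_1d .
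\end{gather*}
Here $\eta\geq0$ is supported in $B_1$, equals $1$ on $B_{1/2}$, has bounded $C^2$ norm, and satisfies $\partial_\nu\eta=0$ on the wall. We choose $\Lambda$, $K$, $C_1$ large in this order, and then $\delta_0$ so small that
\[
|\chi_u|\leq2\Lambda,\qquad \chi_u\cdot\tau\leq-\Lambda/2,\qquad (e\cdot\tau)^2\geq3/4 .
\]
Constants $C'$ may depend on $\Lambda,K,C_1$. The constants $c$, $C$ and those in $O(\cdot)$ do not.

It suffices to bound $\eta|S|$ at a maximum point of $W$. We may assume that $|S|$ is large there, so that $Z$ is comparable to $|S|$. We replace $|\hat S(e,e)|$ by $\pm\hat S(e,e)$, with the sign that preserves the value at this point. The point remains a local maximum, and $Z$ is now a smooth function of $(x,\hat S)$ near it. Write $T=\nabla^2u$, $\cL=A^{ij}\partial_{ij}$ and $A^{ij}_r=\partial A^{ij}/\partial u_r$. Differentiating $A^{ij}S_{ij}=0$ gives
\begin{align}
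\cL u_l&=-A^{ij}_rS_{ij}S_{rl},\label{d1}\\
\cL S_{ls}&=-A^{ij}_r\big(S_{ij}T_{rls}+T_{ijl}S_{rs}+T_{ijs}S_{rl}\big)+O(|S|^3).\label{d2}
\end{align}

\emph{The maximum is not on the wall.} Let $\alpha,\beta$ denote tangential directions. Differentiating $u\cdot\nu=0$ once and twice along the wall gives $\hat S_{\alpha\nu}=0$, $S_{\alpha\nu}=O(1)$ and $T_{\alpha\beta\nu}=O(|S|)$. Since $u\cdot\nu=0$, we have $A^{\alpha\nu}=0$ and $A^{\nu\nu}=\rho$, and $A^{ij}_\nu=0$ unless exactly one of $i,j$ is $\nu$. So \eqref{d1} with $l=\nu$ gives $T_{\nu\nu\nu}=O(|S|)$. The remaining entries $T_{\alpha\nu\nu}$ enter $\partial_\nu Z$ with the factor $\hat S_{\alpha\nu}=0$. Hence $|\partial_\nu\log Z|\leq C$. The vector $\chi_u$ is tangential, so the normal derivative of $\chi(x,u(x))$ is bounded in terms of $\Lambda$ and $K$. For $C_1$ large we get $\partial_\nu W>0$, which excludes a maximum.

\emph{Interior maximum.} Use a frame whose first vector is $\tau$ at the point. Let $v=S_{11}$, and let $S'$ collect the other entries of $S$. Write $|X|_A^2=AX\cdot X$ and $|T|_A^2=A^{ij}T_{ils}T_{jls}$. Then $\tr(AS^2)\geq c|S'|^2$, and $|T|_A$ controls every entry of $T$ except $T_{111}$. Put $\kappa=-A^{11}_1=-(\rho q)''\geq c$. Equations \eqref{d1} and \eqref{d2} become
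\begin{align*}
\cL u_l&=\kappa v^2\delta_{l1}+O(|S||S'|),\\
\cL S_{ls}&=\big(3\kappa v\,\delta_{l1}\delta_{s1}+O(|S'|)\big)T_{111}+O(|S||T|_A+|S|^3).
\end{align*}
We need two properties of $Z$ as a function of $\hat S$. First, $Z^{11}=\partial Z/\partial\hat S_{11}$ satisfies $|Z^{11}|\geq2(e\cdot\tau)^2-1\geq\frac12$, and
\[
Z^{11}T_{111}=\partial_1Z+O(|T|_A+|S|).
\]
Second, $Z\,D^2Z(X,X)+(DZ\cdot X)^2\geq c|X|^2$ for every symmetric $X$. Indeed, the first term controls the part of $X$ orthogonal to $\hat S$, while $DZ\cdot\hat S=Z$ and $|DZ|\leq3$. These facts give
\[
\cL\log Z\geq\big(3\kappa v+O(|S'|)\big)\partial_1\log Z-C|\nabla\log Z|_A^2+c\frac{|T|_A^2}{Z^2}-C|T|_A-C|S|^2 .
\]
The last three terms together are at least $-C|S|^2$. Since $\nabla W=0$, we have $\nabla\log Z=-S\chi_u+O(C'/\eta)$. With $\chi_1=\chi_u\cdot\tau$, it follows that
\[
\cL\log Z\geq-3\kappa\chi_1v^2-C\Lambda|S||S'|-C\Lambda^2\tr(AS^2)-C|S|^2-C'\big(|S|\eta^{-1}+\eta^{-2}\big).
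\]
On the other hand,
\[
\cL\chi\geq\kappa\chi_1v^2-C\Lambda|S||S'|+2K\tr(AS^2)-C'|S| .
\]
Adding these and using $-2\chi_1\geq\Lambda$, we find
\[
0\geq\cL W\geq\kappa\Lambda v^2+(2K-C\Lambda^2)\tr(AS^2)-C|S|^2-C'\big(|S|\eta^{-1}+\eta^{-2}\big).
\]
For $\Lambda$ and then $K$ large, the first three terms on the right add up to at least $|S|^2$. Hence $\eta|S|\leq C'$.
\epf

\noindent\textbf{Proof of Theorem \ref{frame}}. (i) Suppose that the gradients are unbounded near $\bar x\in\bar\Omega$, and let $\bar B_r(\bar x)\subset U$. Let $x_\ep$ maximize $(r-|x-\bar x|)|\nabla u^\ep(x)|$ over $\bar\Omega\cap\bar B_r(\bar x)$. Put $\lambda_\ep=|\nabla u^\ep(x_\ep)|$ and $v^\ep(x)=u^\ep(x_\ep+x/\lambda_\ep)$. Along a subsequence, $|\nabla v^\ep(0)|=1$, $|\nabla v^\ep|\leq2$ within balls whose radii tend to infinity, and $v^\ep$ converges locally uniformly to a Lipschitz flow in $\R^n$ or in a half-space. In the second case the slip condition lets us extend the limit to $\R^n$ by reflection. By Lemma \ref{liou} the limit is a constant $\bar u$, tangent to the limiting wall if there is one. For fixed $R$ and small $\ep$, Lemma \ref{bernstein} applies to $v^\ep(Rx)$ and gives $R\leq C$. This is false for large $R$.

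(ii) Apply Lemma \ref{prop} to the constant sequence $u$.

(iii) On compact subsets of $\Omega\cap U$ the equations are uniformly elliptic for small $\ep$, so only the wall needs attention. We drop the index $\ep$; all bounds are uniform in it. Use normal coordinates $(x',z)$ centred at a wall point, with $z$ the distance to the wall. By (i), $A$ is uniformly Lipschitz and $A\nu=\rho\nu+O(z)$. Hence, for $z_0$ small and $\lambda$ large, $b=\mu(\exp(\lambda(z-|x'|^2))-1)$ satisfies $Lb>0$ in $\{|x'|^2<z<z_0\}$. For small $\mu>0$ we have $b\leq w$ on the boundary of this region, because $w\geq c$ on its top. As $Lw\leq0$, we get $w\geq b$. Moving the centre along the wall, we obtain $w\geq cz$. Consequently
\begin{equation}\label{tric}
AX\cdot X\geq c\big(z|X|^2+(X\cdot\nu)^2\big).
\end{equation}

Let $V$ be the gradient of a local potential in the coordinates $(x',z)$. The problem reads $\dv\mathbf m(x,V)=0$ for $z>0$ and $\mathbf m_n=0$ on $z=0$, with $\mathbf m$ smooth. Let $X^s=L^2_z(H^s_{x'})$. We claim that a local bound for $V$ in $X^s$, $s\geq1$, implies one in $X^{s+1/4}$. The bound for $s=1$ is given by (i).

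By Moser's composition estimate in each slice, smooth functions of $(x,V)$ are locally bounded in $X^s$. Let $i<n$, let $\eta$ be a cutoff, and put $f=\eta V_i$. Differentiating the weak formulation in $x_i$ gives, for all $v\in H^1(\R^n_+)$,
\[
\int\mathbf a\nabla f\cdot\nabla v=\int F\cdot\nabla v+F_0v,
\]
where $\mathbf a=\mathbf m_V$, and where
\[
F=V_i\,\mathbf a\nabla\eta-\eta\,\mathbf m_{x_i}+(\mathbf m\cdot\nabla\eta)e_i,\qquad F_0=\mathbf m\cdot\nabla\partial_i\eta
\]
are bounded in $X^s$. Interpolating between $\mathbf a$ and $I$ off $\supp\eta$, we may assume by \eqref{tric} that $\mathbf a$ is Lipschitz, $\mathbf a-I\in X^s$, and $\mathbf aY\cdot Y\geq c(\min(z,1)|Y|^2+Y_n^2)$.

Let $P_j$ be the Littlewood--Paley projections in $x'$, and $f_j=P_jf$. As in paradifferential calculus \cite{Bo2}, split $\mathbf a=\mathbf a_<+\mathbf a_>$ at frequency $2^{j-5}$. Since $\nabla f=\eta\,\partial_iV+V_i\nabla\eta$ is bounded in $X^{s-1}\cap L^\infty$,
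\[
\|[P_j,\mathbf a]\nabla f\|_2\lesssim2^{-j}\|\nabla\mathbf a\|_\infty\sum_{|l-j|\leq3}\|\nabla f_l\|_2+\|\mathbf a_>\|_2\|\nabla f\|_\infty\lesssim2^{-js}.
\]
Taking $v=P_j^2f$, we get $\int\mathbf a\nabla f_j\cdot\nabla f_j\lesssim2^{-js}\|\nabla f_j\|_2$. For $0<\delta\leq1$ one has the elementary inequality
\[
\int_0^\infty h^2dz\lesssim\delta^2\int_0^\infty h_z^2\,dz+\delta^{-1}\int_0^\infty\min(z,1)h^2dz .
\]
With $h=\nabla_{x'}f_j$ and $\delta=2^{-2j/3}$ it gives $\|\nabla f_j\|_2^2\lesssim2^{2j/3}\int\mathbf a\nabla f_j\cdot\nabla f_j$. Therefore $\|\nabla f_j\|_2\lesssim2^{-j(s-2/3)}$. So $\nabla f$ is bounded in $X^{s-3/4}$, and the claim follows.

Thus $V$ is locally bounded in every $X^s$. Since $\mathbf a^{nn}\geq c$, the equation and the relations $\partial_zV_i=\partial_iV_n$ express $\partial_zV$ as an affine function of $\nabla_{x'}V$, with coefficients smooth in $(x,V)$. Repeated differentiation bounds all derivatives of $V$.
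\epf

\section{Smoothness of the Sonic Limit in $n$ Dimensions}

An \emph{obstacle} will be a compact region whose boundary $\Gamma$ is a $C^\infty$ embedded sphere $S^{n-1}$. Its exterior is denoted by $\Omega$.

\medskip
\noindent Problem $\mathbf P(u_\infty)$: Find a solution $u$ of \eqref{eq} in $\Omega$ such that $u\cdot\nu=0$ on $\Gamma$ and $u(x)\to u_\infty$ as $|x|\to\infty$.

\medskip
We recall the subsonic theory in the form stated in \cite[Theorem 3.1]{HWW}.

\begin{theorem}[Subsonic Flows Past An Obstacle \cite{Be1,Do,DO}]\label{dong}
Fix the direction of $u_\infty$. There is $\hat q\in(0,q_{cr})$ such that $\mathbf P(u_\infty)$ has a uniformly subsonic solution for $|u_\infty|<\hat q$, and $\sup_\Omega|u|\to q_{cr}$ as $|u_\infty|\to\hat q$.
\end{theorem}

These solutions belong to $C^\infty(\bar\Omega)$ by Schauder theory.

\begin{theorem}[Smooth Sonic Limit Past An Obstacle]\label{obstacle}
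Let $u^\ep$ be the flows of Theorem \ref{dong} with $u^\ep_\infty\to\hat u_\infty$ and $|\hat u_\infty|=\hat q$. Then a subsequence converges with all derivatives, uniformly on bounded subsets of $\bar\Omega$, to a solution $u\in C^\infty(\bar\Omega)$ of $\mathbf P(\hat u_\infty)$. Moreover $|u|<q_{cr}$ in $\Omega$ and $\max_\Gamma|u|=q_{cr}$.
\end{theorem}

In particular, every sonic limit past such an obstacle obtained in \cite{HWW} is a classical solution. The topology of $\Gamma$ is used only through the following lemma.

\begin{lemma}\label{flux}
Let $u$ be a locally Lipschitz solution of \eqref{eq} in $\bar\Omega$ with $\rho>0$ and $u\cdot\nu=0$ on $\Gamma$. There is no compact hypersurface $\Sigma\subset\bar\Omega$ with $\partial\Sigma\subset\Gamma$ on which $u$ is everywhere normal and nonzero.
\end{lemma}

\pf Orient $\Sigma$ by $u$, so that the mass flux through $\Sigma$ is positive. Since $\Gamma$ is a sphere, $\partial\Sigma$ bounds a chain in $\Gamma$. Subtracting this chain from $\Sigma$ gives a cycle in $\bar\Omega$, which is homologous to a multiple of $\Gamma$. As $\dv m=0$ and $m\cdot\nu=0$, the flux through $\Sigma$ vanishes, a contradiction.
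\epf

\noindent\textbf{Proof of Theorem \ref{obstacle}}. By Theorem \ref{frame}(i), a subsequence converges locally uniformly on $\bar\Omega$ to a Lipschitz flow $u$. We first identify its limit at infinity. Let $\delta=(q_{cr}-\hat q)/2$ and $\Gamma\subset B_{R_0}$. Let $R_\ep\geq R_0$ be the least radius outside which $|u^\ep-u^\ep_\infty|\leq\delta$. There the components of $u^\ep$ are bounded solutions of the uniformly elliptic equation $Lu_i^\ep=0$. The decay estimate for such solutions in exterior domains \cite{SW} gives
\begin{equation}\label{decay}
|u^\ep(x)-u^\ep_\infty|\leq C(R_\ep/|x|)^\alpha\qquad\mbox{for }|x|\geq R_\ep,
\end{equation}
with $C,\alpha>0$ independent of $\ep$.

Suppose that $R_\ep\to\infty$ along a subsequence. By Theorem \ref{frame}(i) we may assume that $u^\ep(R_\ep x)$ converges locally uniformly to a Lipschitz flow $v$ in $\R^n\setminus\{0\}$. It tends to $\hat u_\infty$ at infinity, and $|v-\hat u_\infty|=\delta$ at some point of the unit sphere. For $l>0$ the function $f=(\pm(v_i-\hat u_{\infty,i})-l)_+$ has bounded support. Since a point has zero capacity, \eqref{cacc} gives $\nabla f^2=0$. Thus $v\equiv\hat u_\infty$, a contradiction. So $R_\ep$ is bounded, and \eqref{decay} shows that $u$ solves $\mathbf P(\hat u_\infty)$.

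Suppose that $x_0\in\Omega$ is sonic. By Theorem \ref{frame}(ii), $u=u(x_0)$ on a component $\Sigma$ of a hyperplane section of $\Omega$ orthogonal to $u(x_0)$. This component is bounded, since $u$ is subsonic at infinity. On $\partial\Sigma$ we have $u(x_0)\cdot\nu=0$, so the hyperplane meets $\Gamma$ orthogonally there. Then $\bar\Sigma$ contradicts Lemma \ref{flux}. Hence $|u|<q_{cr}$ in $\Omega$, and Theorem \ref{frame}(iii) gives the smooth convergence. Finally, $\sup|u^\ep|\to q_{cr}$ and $R_\ep$ is bounded, so $u$ has a sonic point. It must lie on $\Gamma$.
\epf

Parts (ii) and (iii) of Theorem \ref{frame} also give the following alternative.

\begin{theorem}[Sonic Limit Through A Nozzle]
Let $u^\ep$ be smooth subsonic flows in a nozzle with $C^\infty$ wall, for instance those of \cite{DXY} with mass flux tending to the critical value. A subsequence converges to a flow $u$ which is locally Lipschitz up to the wall. Either $u$ is $C^\infty$ up to the wall and subsonic in the interior, or $u$ is sonic and normal on a whole component of a hyperplane section, and this component meets the wall orthogonally.
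\end{theorem}

\section{A Priori Estimate for Linearized Transonic Flow}

In Sections 4 and 5, $\ell\geq n+9$ is a fixed integer depending only on $n$. It is taken large enough for the finitely many commutator estimates in the proof of Theorem \ref{linear}. A \emph{flow of class $C^\ell$ past $\Gamma$} is a solution $u=\nabla\varphi\in C^\ell(\bar\Omega)$ of \eqref{eq} with
\[
\rho>0\ \mbox{ on }\bar\Omega,\qquad u\cdot\nu=0\ \mbox{ on }\Gamma,\qquad \limsup_{|x|\to\infty}|u|<q_{cr}.
\]
It is \emph{transonic} if $|u|>q_{cr}$ somewhere. The existence of a single-valued potential $\varphi$ is automatic for $n\geq3$. For $n=2$ it means that there is no circulation.

\begin{lemma}\label{wall}
A transonic flow has a supersonic point on $\Gamma$.
\end{lemma}

\pf Suppose that $q\leq q_{cr}$ on $\Gamma$, and let $O=\{q>q_{cr}\}$. Where $u\neq0$ put $P=I-\tau\otimes\tau$. Then $\nabla\tau=q^{-1}P\nabla u$, and \eqref{eq} gives $\dv\tau=-k\,\tau\cdot\nabla q/q$. So the field $X=(\tau\cdot\nabla)\tau-(\dv\tau)\tau$ satisfies, on $\bar O$,
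\[
X=\frac{P\nabla q+k(\tau\cdot\nabla q)\tau}{q},\qquad \dv X=\frac{|P\,\nabla u\,P|^2}{q^2}-(\dv\tau)^2\geq-Ck^2 .
\]
Test this inequality with $e^{-\lambda\varphi}\zeta_\ep$, where $\zeta_\ep=\min\{(q-q_{cr})_+/\ep,1\}$ vanishes on $\Gamma$. The gradient of $\zeta_\ep$ is carried by $\{0<q-q_{cr}<\ep\}$. The measure of this set tends to $0$, and $X\cdot\nabla\zeta_\ep\geq-C$ on it. In the limit,
\[
\lambda\int_Oe^{-\lambda\varphi}X\cdot u\geq-C\int_Oe^{-\lambda\varphi}k^2 .
\]
Let $h(q)=\int_{q_{cr}}^q|k(s)|(s\rho(s))^{-1}ds$ for $q\geq q_{cr}$, and $h=0$ otherwise. On $O$ we have $h\geq ck^2$ and $X\cdot u=-m\cdot\nabla h$. An integration by parts gives
\[
\lambda^2\int_Oe^{-\lambda\varphi}\rho q^2h\leq C\int_Oe^{-\lambda\varphi}k^2 .
\]
For large $\lambda$ this forces $O=\emptyset$.
\epf

\begin{lemma}\label{far}
Given $R_0,\sigma>0$, there are $R>R_0$ and $C$ with the following property. If $u=\nabla\varphi_1$ and $u=\nabla\varphi_2$ solve \eqref{eq} for $|x|>R_0$ and satisfy
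\begin{equation}\label{out}
|u|\leq q_{cr}-\sigma\qquad\mbox{for }|x|\geq R_0,
\end{equation}
then $\psi=\varphi_1-\varphi_2$ satisfies
\begin{equation}\label{doub}
\|\psi\|_{L^2(R_0<|x|<2R)}\leq C\|\psi\|_{L^2(R_0<|x|<R)} .
\end{equation}
\end{lemma}

\pf Let $\psi\not\equiv0$. Since $\psi$ grows at most linearly, the function $r^{-(n+3)/2}\|\psi\|_{L^2(R_0<|x|<r)}$ attains its maximum at some $r_*$. It suffices to bound $r_*$ in terms of $R_0$ and $\sigma$.

Suppose that $r_*\to\infty$ along a sequence of pairs. By the De Giorgi--Moser estimates, a subsequence of $\nabla\varphi_i(r_*x)$ converges locally uniformly in $\R^n\setminus\{0\}$. The components of the limits are bounded solutions of uniformly elliptic equations in divergence form. So the origin is removable and the limits are constant. Now $\psi$ solves $\dv(\bar A\nabla\psi)=0$ with $\bar A=\int_0^1A(\nabla\varphi_2+s\nabla\psi)\,ds$. After normalization, $\psi(r_*x)$ therefore converges along a subsequence to a solution $\Psi$ of an elliptic equation with constant coefficients in $\R^n\setminus\{0\}$. By maximality, $\|\Psi\|_{L^2(B_r)}\leq r^{(n+3)/2}$ for all $r>0$, with equality at $r=1$. Thus $|\Psi|\leq C|x|^{3/2}$ everywhere. This makes $\Psi$ entire, then affine, and then zero, a contradiction.
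\epf

Fix a transonic flow $u_0=\nabla\varphi_0$ of class $C^\ell$ past $\Gamma_0$, and a supersonic point $x_0\in\Gamma_0$. Fix $R_0$ and $\sigma$ such that $\Gamma_0\subset B_{R_0-1}$ and \eqref{out} holds, and let $R$ be given by Lemma \ref{far}. For small $\beta\in C^\infty(\Gamma_0)$ let
\[
T_\beta=\mathrm{id}+\beta\nu,\qquad\Gamma_\beta=T_\beta(\Gamma_0).
\]
Here $\beta\nu$ is extended constantly along normals and multiplied by a fixed cutoff supported near $\Gamma_0$. A flow $u=\nabla\varphi$ of class $C^\ell$ past $\Gamma_\beta$ is called \emph{$\delta$-close} if it satisfies \eqref{out} and
\[
\|\beta\|_{C^{\ell+1}}+\|\varphi\circ T_\beta-\varphi_0\|_{C^{\ell+1}(\bar\Omega_0\cap B_{2R})}<\delta .
\]
Its velocity at infinity is not prescribed.

Let $u$ be $\delta$-close, with domain $\Omega$ and wall $\Gamma$. Near a point where $u\neq0$ we use \emph{flow box} coordinates $(t,y)$. Here $t=\varphi-\varphi(T_\beta x_0)$, while $y$ is constant on streamlines and ranges over a ball of $\R^{n-1}$. At the wall, $y=(y',z)$ ranges over a half-ball $z\geq0$. The function $t$ and the field $\partial_t=q^{-2}u\cdot\nabla$ are the same in all boxes. Since $A\nabla t=\rho ku$ is tangent to the streamlines,
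\begin{equation}\label{form}
A\nabla f\cdot\nabla v\,dx=\big(a\,f_tv_t+b\nabla_yf\cdot\nabla_yv\big)\,dt\,dy,
\end{equation}
where $b$ is a symmetric positive definite matrix and $a$ has the sign of $k$. We choose boxes and cutoffs for $u_0$, and obtain those for $u$ by transporting the cutoffs and the cross-sections of the boxes by $T_\beta$. As $\delta\to0$, the coordinates and coefficients then converge in $C^{\ell-2}$ to those of $u_0$.

Fix a box about $x_0$ in which $a\leq-c$. Fix an interval $I$ about $t=0$ and a nonzero smooth function $\theta(y')$ such that $\bar I\times\supp\theta$ is a compact subset of the wall of this box. If $n=2$, there is no variable $y'$ and $\theta=1$. Let $D=\Omega\cap B_{2R}$, and let $\|\cdot\|_{-s}$ be the norm of the dual of $H^s(D)$.

\begin{theorem}[Linear Estimate]\label{linear}
There are $\delta,C_*>0$ such that the following holds for every $\delta$-close flow. Let $g\in C_c^\infty(I)$, and let $\psi\in C^3(\bar D)$ satisfy \eqref{doub} and
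\begin{equation}\label{lin}
\int_DA\nabla\psi\cdot\nabla v\,dx=\int_{z=0}g(t)\theta(y')v\,dt\,dy'+\int_DFv\,dx+\int_\Gamma Gv\,dS
\end{equation}
for all $v\in H^1(D)$ vanishing near $\partial B_{2R}$. Then
\begin{gather*}
\|\psi\|_{-1}+\|g\|_{H^{-1/2}}\leq C_*\cR,\quad\mbox{where}\\
\cR=\|\psi\|_{-2}+\|g\|_{H^{-1}}+\|tg\|_{H^{-1/2}}+\|F\|_{C^1}+\|G\|_{C^1}.
\end{gather*}
\end{theorem}

The boundary datum $g$ appears on the left side. This expresses that the problem is overdetermined.

\medskip
\pf We use finitely many boxes and cutoffs, and finitely many derivatives of the coefficients. So all constants will be uniform for small $\delta$.

\emph{Step 1. Localization.} Let $\chi$ be a cutoff equal to $1$ near $\{q\geq q_{cr}\}$ and supported in $\{q>q_{cr}/2\}\cap B_{R_0}$. Put $f=\chi\psi$. Choose cutoffs $\eta_i$, each supported in a box, with $\sum\eta_i^2=1$ near $\supp\chi$. In a box, write $\|\cdot\|_{(s)}$ for the norm of $L^2_y(H^s_t)$, and set
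\begin{gather*}
|f|_s^2=\sum\|\eta_if\|_{(s)}^2,\qquad|\nabla_yf|_s^2=\sum\|\eta_i\nabla_yf\|_{(s)}^2,\\
N=|f|_{-1/2}+|\nabla_yf|_{-1/2}.
\end{gather*}
A change of box preserves $t$, and locally it changes $y$ independently of $t$. Hence these norms control those formed with any other boxes and cutoffs. By the trace inequality in $z$, $N$ also controls $f|_\Gamma$ in $L^2_{y'}(H^{-1/2}_t)$.

On compact subsets of the subsonic part of $\bar\Omega\cap B_{2R}$, the local elliptic estimates for the conormal problem give
\begin{equation}\label{ell}
\|\psi\|_{H^2}\lesssim\cR .
\end{equation}
This applies near $\supp\nabla\chi$. Therefore
\begin{equation}\label{feq}
\mathcal A(f,v):=\int A\nabla f\cdot\nabla v\,dx=\int_{z=0}g\theta v\,dt\,dy'+\int\tilde Fv\,dx+\int_\Gamma\tilde Gv\,dS,
\end{equation}
where $\tilde F,\tilde G$ are supported in $\supp\chi$ and $\|\tilde F\|_{H^1}+\|\tilde G\|_{H^1}\lesssim\cR$. The last two integrals are thus bounded by $C\cR(|v|_{-1/2}+|\nabla_yv|_{-1/2})$.

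\emph{Step 2. The multiplier.} Let $j(s)$ be even, smooth for $s\neq0$, equal to $-\pi^{-1}\log|s|$ near $0$, and supported in a sufficiently small interval. Let $J$ be convolution with $j$ in $t$ along streamlines, and let $\cH=\partial_tJ$. These operators do not depend on the box, and they commute with $\partial_t$ and $\nabla_y$. The operator $J$ is symmetric of order $-1$, with principal symbol $1/|\xi|$, where $\xi$ is dual to $t$. The operator $\cH$ is an antisymmetric, truncated Hilbert transform. Put
\[
\cM f=Jf-t\,\cH f .
\]
Then $\partial_t\cM f=-t\,\cH f_t$. By \eqref{form},
\[
\mathcal A(f,\cM f)=\sum_i\int\eta_i^2\Big(-ta\,f_t\,\cH f_t-t\,b\nabla_yf\cdot\cH\nabla_yf+b\nabla_yf\cdot J\nabla_yf\Big)dt\,dy .
\]
For a scalar or symmetric matrix $\omega(t)$ with compact support, antisymmetry gives
\[
\int\omega V\cdot\cH V\,dt=\frac12\iint j'(t-s)\big(\omega(t)-\omega(s)\big)V(t)\cdot V(s)\,dt\,ds .
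\]
This kernel has no singularity on the diagonal, because $sj'(s)$ is smooth. So the expression is bounded by the square of a local $H^{-2}$ norm of $V$, \emph{whatever the sign of $\omega$}. We apply this to the first two terms. To the third we apply G\aa rding's inequality in $t$, for each $y$. The result is
\begin{equation}\label{coer}
\mathcal A(f,\cM f)\geq c|\nabla_yf|_{-1/2}^2-C\big(|f|_{-1}^2+|\nabla_yf|_{-1}^2\big).
\end{equation}

\emph{Step 3. A Poincar\'e inequality.} We claim that
\begin{equation}\label{poin}
N\lesssim|\nabla_yf|_{-1/2}.
\end{equation}
Call a point of $\bar\Omega_0$ good if there is a cutoff $\eta$, equal to $1$ near it, such that $\|\eta f\|_{(-1/2)}\lesssim|\nabla_yf|_{-1/2}$ for all $f$ supported in $\supp\chi$, uniformly for sufficiently close flows. The good points form an open set containing the complement of $\supp\chi$. In a box with cross-section $Y$, let $Y'\subset Y$ be open and nonempty, and let $\zeta(t)$ be a cutoff. Poincar\'e's inequality for functions of $y$ with values in $H^{-1/2}_t$ gives
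\[
\|\zeta f\|_{L^2(Y;H^{-1/2})}\lesssim\|\zeta f\|_{L^2(Y';H^{-1/2})}+\|\zeta\nabla_yf\|_{L^2(Y;H^{-1/2})}.
\]
So if one point of a slice $\{t\}\times Y$ is good, all its points are good. A point that is not good would therefore lie on a compact component of a level set of $\varphi_0$ contained in $\supp\chi$. On that component $u_0$ is normal and nonzero, contrary to Lemma \ref{flux}. Thus every point is good, and \eqref{poin} follows by compactness.

\emph{Step 4. The lower order terms.} We claim that, for every $\ep>0$,
\begin{equation}\label{low}
|f|_{-1}+|\nabla_yf|_{-1}\leq\ep N+C_\ep\cR .
\end{equation}
For functions with fixed compact support in a box, a bound on $\|h\|_{(-1/2)}+\|\nabla_yh\|_{(-1/2)}$ gives compactness in $\|\cdot\|_{(-1)}$. Ehrling's lemma then yields $|f|_{-1}\leq\ep N+C_\ep\|\psi\|_{-2}$.

Next let $\Lambda=(\lambda^2-\partial_t^2)^{1/2}$, and take $v=\eta_i\Lambda^{-4}(\eta_if)$ in \eqref{feq}. The right side is $O(N\cR)$. With $V=\Lambda^{-2}\nabla_y(\eta_if)$, the left side equals
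\[
\langle\Lambda^{-2}b\Lambda^2V,V\rangle+O(N|f|_{-1}),
\]
where $b$ has been extended to all $t$. Since $\Lambda^{-2}b\Lambda^2=b+O(1/\lambda)$ as an operator on $L^2$, the first term is at least $c\|V\|_2^2$ for a fixed large $\lambda$. Hence $|\nabla_yf|_{-2}^2\lesssim N(|f|_{-1}+\cR)$. Interpolation between the indices $-2$ and $-1/2$ proves \eqref{low}.

\emph{Step 5. The boundary term.} We work in the box about $x_0$, where the equation is hyperbolic. Put $N_1^2=N^2+\cR^2+N\|g\|_{H^{-1/2}}$. For any cutoff $\eta$ in this box, take $v=\eta\Lambda^{-1}(\eta f)$ in \eqref{feq}. The right side and the term containing $b$ are $O(N_1^2)$. Since $a\leq-c$, G\aa rding's inequality gives
\begin{equation}\label{ft}
\|\eta f\|_{(1/2)}\lesssim N_1 .
\end{equation}
Fix $\eta$ equal to $1$ near the set $(\bar I+\supp j)\times\supp\theta\times\{0\}$, and put $h=\eta f$. Extend $a$ and $b$ to the half-space $z\geq0$, keeping their signs. Let
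\[
\mathcal P=\partial_ta\partial_t+\dv_yb\nabla_y,\qquad\partial_b=b^{z\alpha}\partial_{y_\alpha}.
\]
By \eqref{feq} and \eqref{ft}, the functions $h$, $\nabla h$ and $\mathcal Ph$ are $O(N_1)$ in $L^2_z(H^{-1/2}_{t,y'})$. On $z=0$, the functions $h$ and $\partial_bh+g\theta$ are $O(N+\cR)$ in $H^{-1/2}_{t,y'}$.

Let $(\xi,\xi')$ be dual to $(t,y')$. Let $Q$ be a Fourier multiplier in these variables with a real even symbol of order $-1/2$. We require the symbol to be supported in $|\xi'|\leq2\delta_1|\xi|$, and to equal $|\xi|^{-1/2}$ for $|\xi'|\leq\delta_1|\xi|$, $|\xi|\geq1$. Put $H=Qh$. The commutator $[\mathcal P/b^{zz},Q]$ contains no $\partial_z^2$. It consists of tangential operators of order at most $-1/2$ applied to $h$ and $\nabla h$. So $\|H\|_{H^1}+\|\mathcal PH\|_{L^2}\lesssim N_1$. Multiplying $\mathcal PH$ by $\partial_bH$ and integrating by parts, as in Rellich's identity, we obtain
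\[
\int_{z=0}\Big((\partial_bH)^2-b^{zz}aH_t^2-b^{zz}\,b'\nabla_{y'}H\cdot\nabla_{y'}H\Big)dt\,dy'\lesssim N_1^2 .
\]
Here $b'$ is the Schur complement of $b^{zz}$ in $b$. On $z=0$ we have $\|\nabla_{y'}H\|_2\leq2\delta_1\|H_t\|_2$. Fixing $\delta_1$ small, we conclude that
\[
\|\partial_bH\|_{L^2(z=0)}+\|H_t\|_{L^2(z=0)}\lesssim N_1 .
\]
The commutator $[\partial_b/b^{zz},Q]$ is tangential of order $-1/2$, and $[1/b^{zz},Q]$ has order $-3/2$. So the boundary condition gives $\|Q(g\theta)\|_2\lesssim N_1$. By Plancherel's theorem, $\|g\|_{H^{-1/2}}\lesssim\|Q(g\theta)\|_2+\|g\|_{H^{-1}}$. Hence $\|g\|_{H^{-1/2}}\lesssim N_1$, and therefore $N_1\lesssim N+\cR$.

Finally let $h_\theta(t)=\int h(t,y',0)\theta(y')\,dy'$. The frequencies $|\xi'|\leq\delta_1|\xi|$, $|\xi|\geq1$ contribute at most $C\|H_t\|_{L^2(z=0)}$ to $\|h_\theta\|_{H^{1/2}}$. The others contribute $O(N)$, since $\hat\theta$ decays rapidly. We have proved
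\begin{equation}\label{trace}
\|g\|_{H^{-1/2}}+\|h_\theta\|_{H^{1/2}}\lesssim N+\cR .
\end{equation}

\emph{Step 6. Conclusion.} Take $v=\cM f$ in \eqref{feq}. Since $\|Jg+\cH(tg)\|_{H^{-1/2}}\lesssim\cR$, estimate \eqref{trace} gives
\[
\mathcal A(f,\cM f)=\int\big(Jg+\cH(tg)\big)h_\theta\,dt+O(N\cR)\lesssim\cR(N+\cR).
\]
Together with \eqref{coer}, \eqref{poin} and \eqref{low}, this yields $N\lesssim\cR$. Hence $\|\chi\psi\|_{-1}\lesssim\cR$, and $\|g\|_{H^{-1/2}}\lesssim\cR$ by \eqref{trace}. By \eqref{ell}, $\|(1-\chi)\psi\|_{L^2(\Omega\cap B_R)}\lesssim\cR$, and \eqref{doub} extends this bound to $D$.
\epf

\section{Non-Existence of Smooth Transonic Flows in $n$ Dimensions}

We first show that a given smooth transonic flow is destroyed by small bumps placed at any supersonic point of the wall.

\begin{theorem}[Instability of Smooth Transonic Flows]\label{local}
Let $u_0$ be a transonic flow of class $C^\ell$ past $\Gamma_0$, and let $x_0\in\Gamma_0$ be supersonic. There is an integer $d_0$ with the following property. For every integer $d>d_0$ and every neighbourhood $V$ of $x_0$ in $\Gamma_0$, there are a $d$-dimensional space $E\subset C_c^\infty(V)$ and $\delta>0$ such that the set
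\[
\{\beta\in E:\ \mbox{there is a $\delta$-close flow past }\Gamma_\beta\}
\]
has Hausdorff dimension at most $d_0$.
\end{theorem}

\pf \emph{Step 1. Choice of $d_0$ and $E$.} Let $D_0=\Omega_0\cap B_{2R}$. The dual of $H^1(D_0)$ embeds compactly in the dual of $H^2(D_0)$. So there are $d_0$ and a bounded linear map $\Pi$ from the former into $\R^{d_0}$ with
\begin{equation}\label{Pi}
\|\psi\|_{-2}\leq(16C_*)^{-1}\|\psi\|_{-1}+|\Pi\psi| .
\end{equation}
Let $g_0$ range over a fixed $d$-dimensional subspace of $C_c^\infty(-1,1)$, and let $\mathcal G$ consist of the functions $g(t)=g_0''(t/r)$. By scaling, as $r\to0$ the norms $\|g\|_{H^{-1/2}}$, $\|g\|_{H^{-1}}$ and $\|tg\|_{H^{-1/2}}$ are of order $r$, $r^{3/2}$ and $r^2$ times the norm of $g_0$. We fix $r$ so small that
\begin{equation}\label{small}
C_*\big(\|g\|_{H^{-1}}+\|tg\|_{H^{-1/2}}\big)\leq\tfrac14\|g\|_{H^{-1/2}}\qquad\mbox{for }g\in\mathcal G.
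\end{equation}

We must also arrange that $g\theta$ is supported in $V$ without changing $d_0$. This requires shrinking $\supp\theta$, so we note how Theorem \ref{linear} depends on $\theta$ when $\|\theta\|_2=1$. Apart from this norm, $\theta$ enters its proof only in Step 5, through the tail $\int_{|\xi'|>\delta_1|\xi|}|\hat\theta|^2d\xi'$. There is $\lambda_\theta$ such that this tail, and the tail with weight $|\xi'|$, are at most $|\xi|^{-2}$ for $|\xi|\geq\lambda_\theta$. Hence \eqref{trace} holds with a constant independent of $\theta$ for the parts of $g$ and $h_\theta$ with $|\xi|\geq\lambda_\theta$. The remaining parts are bounded by $C_\theta\|g\|_{H^{-1}}$ and $C_\theta N$. In Step 6, $h_\theta$ is paired only with $Jg+\cH(tg)$. So Theorem \ref{linear} holds with $C_*$ independent of $\theta$, provided the terms $\|g\|_{H^{-1}}+\|tg\|_{H^{-1/2}}$ in $\cR$ are multiplied by a constant $C_\theta$. We use this $C_*$ in \eqref{Pi}. Then we choose $\theta$ with small support, and $r$ so small that $g\theta$ is supported in $V$ and \eqref{small} holds with the extra factor $C_\theta$ on the left.

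On the wall of the box about $x_0$, write $\rho q^2dS=\mu\,dt\,dy'$, so that $\mu>0$. Let $\mu_0$ be this function for $u_0$. Choose an injective linear map $g\mapsto\beta_g$ from $\mathcal G$ to $C_c^\infty(V)$ such that $\beta_g$ approximates
\[
-\mu_0^{-1}\theta(y')\int_{-\infty}^tg(s)\,ds
\]
in $C^3$, with an accuracy to be fixed below. Let $E$ be its range, and let $|\cdot|$ be a norm on $E$.

\emph{Step 2. The difference of two flows.} Let $\nabla\varphi_i$, $i=1,2$, be $\delta$-close flows past $\Gamma_{\beta_i}$ with $\beta_i\in E$. Write $\beta_1-\beta_2=\beta_g$, $T_i=T_{\beta_i}$ and $T=T_1\circ T_2^{-1}=\mathrm{id}+X$. We linearize at $u=\nabla\varphi_2$, on its domain $\Omega$, using Alinhac's good unknown \cite{Al}:
\[
\psi=\varphi_1\circ T-\varphi_2-X\cdot u .
\]
For $|x|\geq R_0$ we have $\psi=\varphi_1-\varphi_2$, so \eqref{doub} holds. The pull-back of the first mass flux is
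\[
(\det DT)\,DT^{-1}m\big(DT^{-\top}\nabla(\varphi_1\circ T)\big).
\]
It is divergence free and tangent to $\Gamma=\partial\Omega$. By Taylor's formula and $\dv m=0$, it equals
\[
m+A\nabla\psi+Y+\mathcal Q,\qquad Y_i=\partial_j(X_jm_i-m_jX_i),
\]
where $m=m(u)$, $A=A(u)$ and $\|\mathcal Q\|_{C^2(\bar D)}\leq C_E(\|\psi\|_{C^3(\bar D)}+|\beta_g|)^2$. The tensor in $Y$ is antisymmetric and $m\cdot\nu=0$. Hence
\[
\int_\Omega Y\cdot\nabla v\,dx=-\int_\Gamma(X\cdot\nu)\,m\cdot\nabla v\,dS=\int_{z=0}\partial_t(\mu X\cdot\nu)\,v\,dt\,dy' .
\]
So $\psi$ satisfies \eqref{lin} with
\[
F=\dv\mathcal Q,\qquad G\,dS=\mathcal Q\cdot\nu\,dS-\big(\partial_t(\mu X\cdot\nu)+g\theta\big)dt\,dy' .
\]
By the choice of $\beta_g$, the last bracket has $C^1$ norm at most $\ep\|g\|_{H^{-1/2}}$. Here $\ep$ can be made arbitrarily small by fixing first the accuracy in Step 1 and then $\delta$. Also $\|\psi\|_{H^\ell}+|\beta_g|\leq C_E\delta$. Since $\ell\geq n+9$, Sobolev's embedding and interpolation give
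\[
\|\psi\|_{C^3}^2\lesssim\|\psi\|_{-1}\|\psi\|_{H^\ell}\leq C_E\delta\|\psi\|_{-1}.
\]
For small $\ep$ and $\delta$, Theorem \ref{linear} and \eqref{small} now imply
\[
\|\psi\|_{-1}+\|g\|_{H^{-1/2}}\leq2C_*\|\psi\|_{-2}.
\]
Composition with $T_2$ changes the norms $\|\cdot\|_{-1}$ and $\|\cdot\|_{-2}$ by a factor of at most $2$. Thus \eqref{Pi} gives
\begin{equation}\label{lip}
|\beta_1-\beta_2|\leq C_E|\Pi(\psi\circ T_2)| .
\end{equation}

\emph{Step 3. Counting dimensions.} To each $\delta$-close flow past $\Gamma_\beta$, $\beta\in E$, assign the point
\[
\pi(\beta,\varphi)=\Pi\big(\varphi\circ T_\beta-(T_\beta-\mathrm{id})\cdot u_0\big)\in\R^{d_0}.
\]
We have $\psi\circ T_2=\varphi_1\circ T_1-\varphi_2\circ T_2-(T_1-T_2)\cdot(u\circ T_2)$ and $u\circ T_2=u_0+O(\delta)$. So $\Pi(\psi\circ T_2)$ differs from $\pi(\beta_1,\varphi_1)-\pi(\beta_2,\varphi_2)$ by at most $C_E\delta|\beta_1-\beta_2|$. For small $\delta$, \eqref{lip} becomes
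\[
|\beta_1-\beta_2|\leq C_E|\pi(\beta_1,\varphi_1)-\pi(\beta_2,\varphi_2)| .
\]
Hence the set in the theorem is a Lipschitz image of a subset of $\R^{d_0}$.
\epf

Let $\mathcal E$ be the space of $C^\infty$ embeddings of $S^{n-1}$ in $\R^n$, with the $C^\infty$ topology. It is an open subset of a Fr\'echet space, and hence a Baire space. Each of its elements bounds an obstacle.

\begin{theorem}[Generic Non-Existence of Smooth Transonic Flows]\label{generic}
Let $n\geq2$. There are an integer $\ell=\ell(n)$ and a dense $G_\delta$ subset of $\mathcal E$ whose obstacles admit no transonic flow of class $C^{\ell+1}$. Thus, past such an obstacle, every potential flow of this class that is subsonic at infinity satisfies $|u|\leq q_{cr}$ everywhere, whatever its speed and direction at infinity.
\end{theorem}

\pf We use the category argument of Fort \cite{Fo}. For an integer $j\geq2$, let $\mathcal E_j$ be the open set of embeddings into $B_{j-1}$. Let $\mathcal K_j$ be the set of functions $\varphi$ on $\R^n$ with $\varphi(0)=0$ and $\|\nabla\varphi\|_{W^{\ell+1,\infty}}\leq j$. It is a compact metric space in the topology of $C^{\ell+1}_{loc}$. Let $\mathcal S_j\subset\mathcal E_j\times\mathcal K_j$ consist of the pairs for which $u=\nabla\varphi$, restricted to the exterior domain $\Omega$, is a flow with
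\[
\rho\geq1/j\ \mbox{ on }\bar\Omega,\qquad\max_{\bar\Omega}|u|\geq q_{cr}+1/j,\qquad|u|\leq q_{cr}-1/j\ \mbox{ for }|x|\geq j .
\]
The set $\mathcal S_j$ is closed in $\mathcal E_j\times\mathcal K_j$. A transonic flow of class $C^{\ell+1}$ has bounded derivatives near infinity by elliptic regularity, and its potential can be extended into the obstacle. So it gives an element of some $\mathcal S_j$.

Take a countable family of closed balls $\mathcal B\subset\mathcal K_j$ whose interiors form a base. Let $\mathcal F_{j,\mathcal B}$ be the projection of $\mathcal S_j\cap(\mathcal E_j\times\mathcal B)$ to $\mathcal E_j$. It is closed in $\mathcal E_j$, since $\mathcal B$ is compact. Its boundary in $\mathcal E_j$ is therefore nowhere dense. It suffices to show that every embedding admitting a transonic flow of class $C^{\ell+1}$ lies in one of these countably many boundaries.

Suppose that $(\iota,\varphi_0)\in\mathcal S_j$ and that $\iota$ lies in none of them. Then $\iota$ is an interior point of $\mathcal F_{j,\mathcal B}$ for every $\mathcal B$ containing $\varphi_0$. Let $\Gamma_0=\iota(S^{n-1})$, $R_0=j$ and $\sigma=1/j$. By Lemma \ref{wall}, the flow $\nabla\varphi_0$ has a supersonic point on $\Gamma_0$. Let $E$ and $\delta$ be given by Theorem \ref{local} with $d=d_0+1$, and take a small ball $\mathcal B$ containing $\varphi_0$. For every sufficiently small $\beta\in E$, the embedding $T_\beta\circ\iota$ belongs to $\mathcal F_{j,\mathcal B}$, so there is a $\delta$-close flow past $\Gamma_\beta$. The set in Theorem \ref{local} then has dimension $d_0+1$, a contradiction.
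\epf

\begin{remark}
The set in Theorem \ref{generic} meets every open class of obstacles in a dense $G_\delta$ subset. So the conclusion holds, for example, for generic convex bodies with positive curvature. Together with Theorem \ref{obstacle}, it shows that past a generic obstacle the subsonic flows are smooth up to and including the critical speed, and cannot be continued as smooth flows with a supersonic region.
\end{remark}

\begin{remark}
We have not tried to minimize $\ell$, and Theorem \ref{generic} does not cover flows that are merely continuous. Nor does it decide whether the maximal speed is monotone in $|u_\infty|$, so it does not exclude flows without supersonic points at some speeds above $\hat q$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989).

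\bibitem{An} Y. Angelopoulos, Instability results for transonic flows past airfoils, arXiv:2109.13369.

\bibitem{Be1} L. Bers, Existence and uniqueness of a subsonic flow past a given profile, Comm. Pure Appl. Math. 7 (1954).

\bibitem{Be2} L. Bers, Mathematical Aspects of Subsonic and Transonic Gas Dynamics, Wiley, 1958.

\bibitem{Bo1} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, Ann. Inst. Fourier 19 (1969).

\bibitem{Bo2} J.-M. Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem{Ch} G.-Q. Chen, Morawetz's contributions to the mathematical theory of transonic flows, shock waves, and partial differential equations of mixed type, Bull. Amer. Math. Soc. 61 (2024).

\bibitem{CDSW} G.-Q. Chen, C. M. Dafermos, M. Slemrod and D. Wang, On two-dimensional sonic-subsonic flow, Comm. Math. Phys. 271 (2007).

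\bibitem{CHW} G.-Q. Chen, F. Huang and T.-Y. Wang, Subsonic-sonic limit of approximate solutions to multidimensional steady Euler equations, Arch. Ration. Mech. Anal. 219 (2016).

\bibitem{Co} L. P. Cook, A uniqueness proof for a transonic flow problem, Indiana Univ. Math. J. 27 (1978).

\bibitem{DS} D. De Silva and O. Savin, Minimizers of convex functionals arising in random surfaces, Duke Math. J. 151 (2010).

\bibitem{Do} G.-C. Dong, Nonlinear Partial Differential Equations of Second Order, Amer. Math. Soc., 1991.

\bibitem{DO} G.-C. Dong and B. Ou, Subsonic flows around a body in space, Comm. Partial Differential Equations 18 (1993).

\bibitem{DXY} L. Du, Z. Xin and W. Yan, Subsonic flows in a multi-dimensional nozzle, Arch. Ration. Mech. Anal. 201 (2011).

\bibitem{EG} L. C. Evans and R. F. Gariepy, Measure Theory and Fine Properties of Functions, CRC Press, 1992.

\bibitem{FG} R. Finn and D. Gilbarg, Three-dimensional subsonic flows, and asymptotic estimates for elliptic partial differential equations, Acta Math. 98 (1957).

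\bibitem{Fo} M. K. Fort, Jr., Points of continuity of semi-continuous functions, Publ. Math. Debrecen 2 (1951).

\bibitem{GS} D. Gilbarg and M. Shiffman, On bodies achieving extreme values of the critical Mach number, I, J. Rational Mech. Anal. 3 (1954).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.

\bibitem{HWW} F. Huang, T. Wang and Y. Wang, On multi-dimensional sonic-subsonic flow, arXiv:1103.0078.

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, Linear and Quasilinear Elliptic Equations, Academic Press, 1968.

\bibitem{Moo} C. Mooney, Minimizers of convex functionals with small degeneracy set, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{Mo} C. S. Morawetz, On the non-existence of continuous transonic flows past profiles I, II, III, Comm. Pure Appl. Math. 9 (1956), 10 (1957), 11 (1958).

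\bibitem{SW} J. Serrin and H. F. Weinberger, Isolated singularities of solutions of linear elliptic equations, Amer. J. Math. 88 (1966).

\bibitem{Sh} M. Shiffman, On the existence of subsonic flows of a compressible fluid, J. Rational Mech. Anal. 1 (1952).

\bibitem{WX1} C. Wang and Z. Xin, Smooth transonic flows in de Laval nozzles, arXiv:1304.2473.

\bibitem{WX2} C. Wang and Z. Xin, Regular subsonic-sonic flows in general nozzles, Adv. Math. 380 (2021).

\bibitem{XX} C. Xie and Z. Xin, Global subsonic and subsonic-sonic flows through infinitely long nozzles, Indiana Univ. Math. J. 56 (2007).

\end{thebibliography}

\end{document}
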